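\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Discrete Mixed Quantization and Absolutely Continuous Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

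\begin{document}

\begin{abstract}
We prove strong uniform quantum ergodicity for Jacobi operators on vector bundles over nonregular graphs. Besides local convergence to a tree, the large scale limit needs only an ergodicity condition and absolutely continuous spectrum, with no spectral gap and no bound on Green functions. We also prove that both conditions are necessary for quantum ergodicity with uniformly integrable densities.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Quantum ergodicity (QE) was proved for large regular graphs by Anantharaman-Le Masson \cite{ALM}, and for averaging operators on the sphere by Brooks-Le Masson-Lindenstrauss \cite{BLL}. Ma \cite[Theorem 1.4]{Ma} recently united the two limits in a theorem on vector bundles over regular graphs. It has a scale parameter $m$ and a spin parameter $p$, and gives equidistribution as soon as $\max(m,p)\to\infty$. That theorem requires a uniform spectral gap, and its extension to nonregular graphs is posed as a question in \cite[\S\,13.2.4]{Ma}.

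For scalar operators on nonregular graphs, the main result is due to Anantharaman-Sabri \cite{AS}. Their guiding principle is that purely absolutely continuous spectrum of the limiting tree should imply QE. Their theorem assumes considerably more: the imaginary parts of the Green functions must have negative moments of every order, uniformly up to the real axis. It also assumes degrees at least three, bounded potentials, and a two-sided spectral gap.

In this paper, we prove the principle itself, in the strong uniform form of \cite{Ma}, and we prove its converse.

\subsection{Geometric setup}

\subsubsection{Jacobi graphs}

Fix $d\geqslant3$. A \emph{Jacobi tree} is a tree $\T$ with degrees at most $d$, weights $w_{xy}=w_{yx}\in[1/d,d]$ on its edges, and a real potential $V$, possibly unbounded. It carries the selfadjoint operator
\begin{equation}\label{H}
(H_\T u)(x)=V(x)u(x)+\sum_{y\sim x}w_{xy}u(y).
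\end{equation}
For $z=\lambda+\ii\eta$ with $\eta>0$, put $G_z=(H_\T-z)^{-1}$ and $\rho_z(x)=\Im G_z(x,x)$. Let $\mu_x$ be the spectral measure at $x$. Rooted Jacobi trees $(\T,o)$ form a Polish space $\mathscr T$ in the local topology. For a law $\PP$ on $\mathscr T$, set
\begin{equation}
\nu=\E\mu_o,\qquad \sigma=\E\mu_o^{\mathrm{sing}}.
\end{equation}
Thus $\nu$ is the density of states, and $\sigma(I)=0$ means that $\mu_o$ is almost surely absolutely continuous on $I$.

A \emph{Jacobi graph} is a finite quotient $X=\Gamma\backslash\T$, where $\Gamma$ acts freely on vertices and edges and preserves $(w,V)$. We assume that $X$ has more edges than vertices. Leaves, loops, and multiple edges are allowed. We write $\av_x$ for the average over $x\in X$ of a $\Gamma$-invariant quantity.

\subsubsection{Complex geometry}

Let $(L,h^L)$ be a positive line bundle over a compact connected complex manifold $N$, with volume normalized to one. The case of a point is allowed. We assume that the group $\mathsf G$ of holomorphic isometries of $(L,h^L)$ has a dense orbit in $N$, as it does under the hypotheses of \cite[Theorem 1.4]{Ma}. Let $P_p$ be the projection onto $\mathcal H_p=H^{(0,0)}(N,L^p)$, and let $T_{f,p}=P_pfP_p$ for $f\in L^2(N)$.

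Fix a closed, absolutely convex, $\mathsf G$-invariant subset $\B$ of the unit ball of $L^2(N)$, with $1\in\B$. Examples are the unit balls of $L^2$, of $L^\infty$, and of the Lipschitz functions.

\subsubsection{A double series of vector bundles}

Let $X_m=\Gamma_m\backslash\T_m$ be Jacobi graphs with morphisms $\Gamma_m\to\mathsf G$, and put
\[
F_{m,p}=\Gamma_m\backslash(\T_m\times\mathcal H_p).
\]
Formula \eqref{H} defines an operator $H_{m,p}$ on the sections of $F_{m,p}$. These form a space of dimension $\dim F_{m,p}=|X_m|\dim\mathcal H_p$, with an orthonormal eigenbasis $(\lambda_i,u_i)$. For $p=0$ we obtain the scalar operator on $X_m$.

Let $\mathscr O_{m,k}$ be the set of $\Gamma_m$-equivariant maps $\Q\colon\T_m^2\to\B$ that vanish when $\dist(x,y)>k$. The mixed quantization of $\Q$ and its mean at energy $z$ are
\begin{equation}\label{mean}
\begin{split}
(T_{\Q,p}u)(x)&=\sum_yT_{\Q(x,y),p}u(y),\\
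\langle\Q\rangle_z&=\frac{\av_x\sum_y\Im G_z(x,y)\int_N\Q(x,y)}{\av_x\rho_z(x)},
\end{split}
\end{equation}
where $G_z$ is the Green function of $\T_m$. For a compact interval $I$, define the quantum variance
\begin{equation}\label{var}
\Var^I_\eta(\Q,p)=\frac1{\dim F_{m,p}}\sum_{\substack{i,j:\ \lambda_i\in I\\|\lambda_i-\lambda_j|\leqslant\eta}}\big|\langle T_{\Q,p}u_i,u_j\rangle-\delta_{ij}\langle\Q\rangle_{\lambda_i+\ii\eta}\big|^2.
\end{equation}
The terms $i=j$ form the usual variance. The whole sum is independent of the eigenbasis.

\subsubsection{Some assumptions}

Let $\PP_m$ be the law of $(\T_m,x)$ for uniform $x\in X_m$, and let $\nu_m,\sigma_m$ be the associated measures.

\textbf{[BST]} The laws $\PP_m$ converge to a law $\PP$. Moreover, for each $R$, the proportion of $x\in X_m$ with $\dist(x,\gamma x)\leqslant R$ for some $\gamma\in\Gamma_m\setminus\{1\}$ tends to zero.

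\textbf{[ERG]} For each $\varepsilon>0$ there is $\delta>0$ such that, for all large $m$ and all equivariant $f\colon\T_m\to\B$,
\begin{equation}\label{erg}
\av_x\sum_{y\sim x}\|f(x)-f(y)\|^2\leqslant\delta\quad\Longrightarrow\quad\av_x\|f(x)-\bar f\|^2\leqslant\varepsilon.
\end{equation}
Here $\bar f=\av_x\int_Nf(x)$, and the norms are those of $L^2(N)$. We call the two averages in \eqref{erg} the \emph{energy} and the \emph{variance} of $f$.

\textbf{[FREE]} The group $\Gamma_m$ acts faithfully on $N$.

\textbf{[DEN]} The group $\Gamma_m$ has a dense orbit in $N$.

The spectral gap condition \textbf{[EXP]} of \cite{Ma} implies \textbf{[DEN]}, and it implies \textbf{[ERG]} for every $\B$.

\subsection{Main results}

\subsubsection{Strong uniform QE}

\begin{theo}\label{t1}
There is $C=C(d,k)$ such that the following statements hold for every compact interval $I$.
\begin{enumerate}
\item Assume \textbf{[BST]} and \textbf{[ERG]}. Then
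\[
\limsup_{\eta\to0}\limsup_{m\to\infty}\sup_{p}\sup_{\Q\in\mathscr O_{m,k}}\Var^I_\eta(\Q,p)\leqslant C\sigma(I).
\]
\item Fix $m$, and assume \textbf{[FREE]} and \textbf{[DEN]}. Then for $\Q\in\mathscr O_{m,k}$,
\[
\limsup_{\eta\to0}\limsup_{p\to\infty}\Var^I_\eta(\Q,p)\leqslant C\sigma_m(I).
\]
\item Assume \textbf{[BST]}, \textbf{[ERG]}, and, for every $m$, \textbf{[FREE]} and \textbf{[DEN]}. Then for any series $\Q_m\in\mathscr O_{m,k}$,
\[
\limsup_{\eta\to0}\limsup_{\max(m,p)\to\infty}\Var^I_\eta(\Q_m,p)\leqslant C\max\big(\sigma(I),\sup_m\sigma_m(I)\big).
\]
\end{enumerate}
In particular, each limit is zero when the trees involved have purely absolutely continuous spectrum in $I$.
\end{theo}

The proof is in \S\,\ref{sQE}. For $d$-regular graphs with $w=1$ and $V=0$, we have $\sigma=\sigma_m=0$. If also $k=0$, then $\langle\Q\rangle_z$ is the plain average of $\Q$. So part (3) with $I=[-d,d]$ contains \cite[Theorem 1.4]{Ma}. Part (1) with $p=0$ contains the two QE theorems of \cite[\S\,1.2]{AS}.

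The measures $\sigma_m$ are purely atomic \cite{ABS}. They vanish whenever $X_m$ is regular, whatever the weights and the potential \cite{Ao}.

\subsubsection{From spatial to spectral delocalization}

Take $p=0$. We say that the eigenbases are \emph{delocalized in $I$}, denoted by \textbf{[DEL]}, if there are functions $\theta_{m,i}\colon X_m\to[0,\infty)$ such that
\begin{gather}
\lim_{m\to\infty}\sup_{|a|\leqslant1}\frac1{|X_m|}\sum_{\lambda_i\in I}\big|\langle au_i,u_i\rangle-\av_xa(x)\theta_{m,i}(x)\big|=0,\label{del1}\\
\lim_{M\to\infty}\limsup_{m\to\infty}\frac1{|X_m|}\sum_{\lambda_i\in I}\av_x\big(\theta_{m,i}(x)-M\big)_+=0.\label{del2}
\end{gather}
In words, the eigenfunctions equidistribute with respect to some uniformly integrable densities. For instance, a bound $\|u_i\|_{\ell^q}\leqslant C|X_m|^{1/q-1/2}$ with $q>2$ gives \textbf{[DEL]}, with $\theta_{m,i}=|X_m||u_i|^2$.

Call a unimodular law \emph{branching} if it is ergodic and $\E\deg o>2$. By Lemma \ref{lbr}, the limit $\PP$ is branching under \textbf{[BST]} and \textbf{[ERG]}.

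\begin{theo}\label{t2}
Assume \textbf{[BST]} with a branching limit, and assume \textbf{[DEL]} in $I$. Then, almost surely, the singular part of $\mu_o$ in the interior of $I$ is carried by the atoms of $\nu$.
\end{theo}

\subsubsection{A characterization}

\begin{theo}\label{t3}
Assume \textbf{[BST]} with a branching limit. Let $I$ be a compact interval with $\nu(I)>0$ and $\nu(\partial I)=0$. The following conditions are equivalent.
\begin{enumerate}
\item \textbf{[ERG]} holds, and $\sigma(I)=0$.
\item \textbf{[DEL]} holds in $I$, and
\begin{equation}\label{qe}
\lim_{\eta\to0}\limsup_{m\to\infty}\sup_p\sup_{\Q\in\mathscr O_{m,0}}\Var^I_\eta(\Q,p)=0.
\end{equation}
\end{enumerate}
Under (1), \textbf{[DEL]} holds for every choice of eigenbases.
\end{theo}

Theorems \ref{t2} and \ref{t3} are proved in \S\,\ref{sconv}.

\subsection{The Anderson model}

Let $X_m$ be locally tree-like $d$-regular expanders with $|X_m|\geqslant m$. Take $N$ to be a point, $w=1$, and independent potentials with a common bounded density. By the bounded differences inequality, \textbf{[BST]} holds almost surely, and the limit is the Anderson model on the Bethe lattice. Its density of states has no atoms, by the Wegner estimate.

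Theorems \ref{t1}--\ref{t3} then give QE on every compact interval of purely absolutely continuous spectrum, at any strength of the disorder, and show that \textbf{[DEL]} fails on every other compact interval. QE was proved in \cite{AS2} for weak, bounded disorder. Our result also applies to unbounded potentials, for which Aggarwal-Lopatto \cite{AgL} located the mobility edges at large degree.

\subsection{The method}

The variance is controlled by the kernel $\eta G_z\Q G_z^*$. On a tree, this kernel is determined by a function on oriented edges, which solves a discounted equation for a nonbacktracking Markov chain. The energy of this function is $O(\eta)$, with no assumption on the spectrum. Ergodicity then makes the function almost constant. Absolute continuity is needed only for the uniform integrability of $\rho_z$. The converse comes from a percolation argument on the tree.

\subsection{Related works}

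\subsubsection{Discrete QE}

A Markov chain built from the imaginary parts of Green functions already appears in \cite{AS}, where it is estimated through moment bounds. We replace those bounds by Proposition \ref{penergy} and Lemma \ref{llive}.

Bordenave-Letrouit-Sabri \cite{BLS} use traces of resolvents, as we do in \S\,\ref{sQE}, to prove quantum mixing on Schreier graphs. Their limits need not be trees. They assume bounds on the spectral density, together with either restricted observables or strong convergence. By McKenzie \cite{McK}, expansion without a hypothesis such as \textbf{[BST]} does not imply QE. The use of nearly diagonal terms, as in \eqref{var}, to characterize ergodicity goes back to Sunada \cite{Su} and Zelditch \cite{Ze}. Kim-Ma \cite{KM} extend mixed quantization to cat maps.

\subsubsection{Spectra of random trees}

Liu-Lopatto \cite{LL} transfer the mobility edge of \cite{AgL} to random regular graphs, for intensities averaged over an energy window. Zero-one laws for $\Im G$ are familiar for the Anderson model \cite{AW}. Our study of singular spectrum is inspired by Salez's analysis of atoms \cite{Sa}. Mutual singularity of spectral measures was considered on the line by Deift-Simon \cite{DS}.

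\subsection{Organization of the paper}

In \S\,\ref{sun}, we derive properties of the limiting law. In \S\,\ref{smq}, we reduce traces on $F_{m,p}$ to sums on the tree. In \S\,\ref{snb}, we prove the main estimate. In \S\,\ref{sQE}, we prove QE, and in \S\,\ref{sconv}, its converse. In \S\,\ref{sq}, we state what remains open.

Throughout, $B(x,r)$ is a ball in the tree, and $b=b(d,k)$ is the largest possible size of a ball of radius $k$. A constant $C$ depends only on $d$, $k$, and its subscripts.

\section{Unimodular Trees}\label{sun}

In this section, we recall mass transport and relate it to \textbf{[ERG]}. Our reference is Aldous-Lyons \cite{AL}.

A law $\PP$ is unimodular if
\[
\E\sum_yF(\T,o,y)=\E\sum_yF(\T,y,o)\quad\text{for all measurable }F\geqslant0.
\]
It is ergodic if events independent of the choice of root have probability zero or one. On a Jacobi graph, $\av_x\sum_yF(x,y)=\av_x\sum_yF(y,x)$ for all $\Gamma$-invariant $F\geqslant0$. Hence the laws $\PP_m$ and their limits are unimodular. We use two facts about unimodular laws. A property that holds almost surely at the root holds almost surely at every vertex \cite[Lemma 2.3]{AL}. If the graph is almost surely infinite, then $\E\deg o\geqslant2$ \cite[Theorem 6.1]{AL}.

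\begin{lemma}\label{lbr}
\textup{(1)} Under \textbf{[BST]} and \textbf{[ERG]}, the law $\PP$ is branching.

\textup{(2)} Each $\PP_m$ is branching. If $\Gamma_m$ satisfies \textbf{[DEN]} and $\B$ is compact, then the constant series $(X_m,X_m,\dots)$ satisfies \textbf{[ERG]}.
\end{lemma}

\begin{proof}
(1) Let $E$ be an invariant event. Approximate $1_E$ in $L^2(\PP)$ by a continuous $F\colon\mathscr T\to[0,1]$. The energy of $x\mapsto F(\T_m,x)$ has a limit at most $4d\|F-1_E\|_2^2$, and its variance tends to that of $F$. So \textbf{[ERG]} forces $\PP(E)\in\{0,1\}$.

By \textbf{[BST]}, $|X_m|\to\infty$. If $\E\deg o\leqslant2$, a spanning tree of $X_m$ contains all but $o(|X_m|)$ edges. Some edge of this spanning tree cuts it into two parts, each with at least $(|X_m|-1)/d$ vertices. The indicator of one part contradicts \textbf{[ERG]}.

(2) The first claim holds because $X_m$ is connected and has more edges than vertices. For the second, the equivariant maps $\T_m\to\B$ form a compact set. A map of zero energy is a single $\Gamma_m$-invariant function on $N$. It is constant, because the closure of $\Gamma_m$ in the isometry group of $N$ is transitive. Compactness now gives \eqref{erg}.
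\end{proof}

\section{Mixed Quantization}\label{smq}

In \S\,\ref{ssT}, we recall properties of Toeplitz operators. In \S\,\ref{ssL}, we prove a trace formula. We follow \cite[\S\S\,9, 10]{Ma}, with changes that allow unbounded potentials.

\subsection{Toeplitz operators}\label{ssT}

Let $\tr_p$ be the normalized trace on $\mathcal H_p$.

\begin{lemma}\label{lT}
For $f,g\in L^2(N)$, we have $\tr_pT_{f,p}=\int_Nf$ and $\tr_p[T_{f,p}^*T_{f,p}]\leqslant\|f\|^2$. As $p\to\infty$,
\[
\tr_p[T_{f,p}^*T_{g,p}]\to\int_N\bar fg,\qquad\tr_p[T_{f,p}^*T_{g,p}\gamma]\to0,
\]
where $\gamma\in\mathsf G$ acts nontrivially on $N$, and the bar denotes conjugation.
\end{lemma}

\begin{proof}
The Bergman density $P_p(\xi,\xi)$ is continuous and $\mathsf G$-invariant, so it equals $\dim\mathcal H_p$. Together with $T_{f,p}^*T_{f,p}\leqslant T_{|f|^2,p}$, this proves the first two claims.

For the limits, we may therefore assume that $f,g$ are continuous. Let $n=\dim_{\mathbb C}N$. We have $\dim\mathcal H_p\asymp p^n$, and by \cite[Theorem 1]{MM},
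\[
|P_p(\xi,\xi')|\leqslant C_Np^ne^{-c\sqrt p\,\dist(\xi,\xi')}\quad\text{for some }c>0.
\]
Thus the probability density $|P_p|^2/\dim\mathcal H_p$ on $N^2$ concentrates on the diagonal, and $\|[P_p,g]\|_{\mathrm{HS}}^2=o(\dim\mathcal H_p)$. So we may replace $T_{f,p}^*T_{g,p}$ by $T_{\bar fg,p}$, which gives the first limit. The second trace is then bounded by
\[
\frac{\|fg\|_\infty}{\dim\mathcal H_p}\int_N|P_p(\gamma^{-1}\xi,\xi)|\,d\xi.
\]
This tends to zero by dominated convergence, since the fixed points of $\gamma$ form a proper analytic subset.
\end{proof}

In particular, $\|T_{\Q,p}\|_{\mathrm{HS}}^2\leqslant b^2\dim F_{m,p}$ for $\Q\in\mathscr O_{m,k}$.

\subsection{Trace formula}\label{ssL}

Write $H=V+H^0$, so that $\|H^0\|\leqslant d^2$. The resolvents $(H\pm2\ii d^2)^{-1}$ are given by Neumann series in $H^0$ and $(V\pm2\ii d^2)^{-1}$. By the Stone-Weierstrass theorem, for $\varphi\in C(\R\cup\{\infty\})$, the operator $\varphi(H)$ is therefore a norm limit of noncommutative polynomials in these three operators. The approximation is uniform over all Jacobi trees and all bundles. In particular, the entries of $\varphi(H_\T)$ near the root are continuous in the local topology.

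We consider two limits. The \emph{large scale limit} is $m\to\infty$ under \textbf{[BST]}, uniformly in $p$ and in the kernels. The \emph{large spin limit} is $p\to\infty$ under \textbf{[FREE]}, with $m$ and the kernels fixed. For equivariant $L^2(N)$-valued kernels, put
\[
(\Q,\W)_p=\av_x\sum_y\tr_p\big[T_{\Q(x,y),p}^*T_{\W(x,y),p}\big].
\]

\begin{prop}\label{ptrace}
Let $\Q,\Q'\in\mathscr O_{m,k}$ and $\varphi,\psi\in C(\R\cup\{\infty\})$. In either limit,
\begin{multline*}
\frac1{\dim F_{m,p}}\Tr\big[T_{\Q,p}^*\varphi(H_{m,p})T_{\Q',p}\psi(H_{m,p})\big]\\
=\big(\Q,\varphi(H_{\T_m})\Q'\psi(H_{\T_m})\big)_p+o(1),
\end{multline*}
where kernels are multiplied as matrices indexed by $\T_m$. The error is uniform for $\varphi,\psi$ in compact sets.
\end{prop}

\begin{proof}
Both sides are bounded by $C$ times the product of the operator norms of the two functions of $H$. So we may replace these functions by polynomials as above. The operator under the trace then has a kernel $K$ of some finite range $R$. Its entries are sums of boundedly many terms $T_{f,p}^*T_{g,p}$, with $f,g$ bounded in $L^2(N)$.

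The normalized trace equals $\av_x\sum_\gamma\tr_p[K(x,\gamma x)\gamma]$, and $\gamma=1$ gives the main term. The other terms are bounded by Lemma \ref{lT}, and vanish unless $\dist(x,\gamma x)\leqslant R$. They are negligible by \textbf{[BST]} in the first limit, and by Lemma \ref{lT} in the second.
\end{proof}

\section{Nonbacktracking Energy}\label{snb}

This section contains the main estimate. In \S\,\ref{ssG}, we list identities for Green functions on trees. In \S\,\ref{ssE}, we prove an energy inequality. In \S\,\ref{ssC}, we study the edges that conduct at real energies. In \S\,\ref{ssM}, we combine these results.

\subsection{Green functions}\label{ssG}

We omit $z=\lambda+\ii\eta$ from the notation. For an oriented edge $e=(x,y)$, let $e^-=x$ and $\bar e=(y,x)$. Let $\T_e$ be the component of $y$ after deleting the edge. Write $e\to e'$ if $e'=(y,v)$ with $v\neq x$. Set
\[
h_e(v)=(H|_{\T_e}-z)^{-1}(y,v),\qquad g_e=h_e(y),\qquad\beta_e=w_e^2\Im g_e.
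\]
The resolvent identity and the Schur complement formula give, for $v\in\T_e$ and $t\notin\T_e$,
\begin{gather}
G(t,v)=-G(t,x)w_eh_e(v),\label{g1}\\
G(y,v)=\frac{G(y,y)}{g_e}h_e(v),\qquad G(y,y)=\frac{g_e}{1-w_e^2g_eg_{\bar e}},\label{g2}\\
\Im g_e=|g_e|^2\Big(\eta+\sum_{e\to e'}\beta_{e'}\Big),\qquad\rho(x)=|G(x,x)|^2\Big(\eta+\sum_{f^-=x}\beta_f\Big).\label{g3}
\end{gather}
We also have the Ward identities
\begin{equation}\label{g4}
\eta\sum_vG(s,v)\overline{G(t,v)}=\Im G(s,t),\qquad\eta w_e^2\sum_v|h_e(v)|^2=\beta_e,
\end{equation}
valid for all vertices $s,t$.

For a kernel $\Q\in\mathscr O_{m,k}$, define the equivariant $L^2(N)$-valued functions
\begin{equation}\label{defW}
\begin{split}
\W(x,y)&=\eta\sum_{v,v'}G(x,v)\Q(v,v')\overline{G(y,v')},\qquad U(x)=\frac{\W(x,x)}{\rho(x)},\\
q(e)&=\frac{\eta w_e^2}{\beta_e}\sum_{v,v'\in\T_e}h_e(v)\Q(v,v')\overline{h_e(v')}.
\end{split}
\end{equation}
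By \eqref{g4} and the Schur test,
\begin{equation}\label{bounds}
\begin{gathered}
U(x),q(e)\in b\B,\qquad\|\W(x,y)\|\leqslant b\sqrt{\rho(x)\rho(y)},\\
|\Im G(x,y)|\leqslant\sqrt{\rho(x)\rho(y)}.
\end{gathered}
\end{equation}
For the identity kernel $\mathbf 1(x,y)=\delta_{xy}$, we have $\W=\Im G$ and $q=1$. Finally, \eqref{g1} gives, for $s,t\notin\T_e$,
\begin{equation}\label{branch}
\eta\sum_{v,v'\in\T_e}G(s,v)\Q(v,v')\overline{G(t,v')}=G(s,e^-)\overline{G(t,e^-)}\beta_eq(e).
\end{equation}

\subsection{The energy inequality}\label{ssE}

For $e\to e'$ meeting at $y$, define the \emph{conductance}
\[
c(e,e')=|G(y,y)|^2\beta_{\bar e}\beta_{e'}.
\]
Let $\mathcal D(y)$ be the sum of $c(e,e')\|q(e)-q(e')\|^2$ over all such pairs at $y$.

\begin{prop}\label{penergy}
On any Jacobi graph, $\av_y\mathcal D(y)\leqslant C\eta\av_y\rho(y)$.
\end{prop}

\begin{proof}
For $e=(x,y)$, put
\[
\tau_e=\beta_{\bar e}|G(y,y)|^2\frac{\Im g_e}{|g_e|^2}=\frac{w_e^2\Im g_e\Im g_{\bar e}}{|1-w_e^2g_eg_{\bar e}|^2}.
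\]
The second expression, which comes from \eqref{g2}, shows that $\tau_e=\tau_{\bar e}$. By \eqref{g3} and the symmetry $c(e,e')=c(\bar e',\bar e)$,
\begin{equation}\label{rows}
\sum_{e':\,e\to e'}c(e,e')\leqslant\tau_e,\qquad\sum_{e:\,e\to e'}c(e,e')\leqslant\tau_{e'}.
\end{equation}

By \eqref{g2},
\[
\tau_eq(e)=\eta\beta_{\bar e}\sum_{v,v'\in\T_e}G(y,v)\Q(v,v')\overline{G(y,v')}.
\]
Apply \eqref{branch} to the pairs $(v,v')$ that lie in a common $\T_{e'}$ with $e\to e'$. This gives
\begin{equation}\label{rec}
\tau_eq(e)=\sum_{e\to e'}c(e,e')q(e')+\eta s(e),
\end{equation}
where $\eta s(e)$ collects the remaining pairs. These lie in $B(y,k)$ whenever $\Q(v,v')\neq0$. For $v\in\T_e$, equations \eqref{g1} and \eqref{g4} give
\[
\beta_{\bar e}|G(y,v)|^2=\eta\sum_{t\in\T_{\bar e}}|G(v,t)|^2\leqslant\rho(v).
\]
Hence $\|s(e)\|\leqslant b\sum_{v\in B(y,k)}\rho(v)$.

Now expand the squares in $\mathcal D$, and sum over the oriented edges of $X$. By \eqref{rows} and \eqref{rec},
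\begin{align*}
\sum_{y\in X}\mathcal D(y)&\leqslant2\sum_e\tau_e\|q(e)\|^2-2\Re\sum_{e\to e'}c(e,e')\langle q(e'),q(e)\rangle\\
&=2\eta\Re\sum_e\langle s(e),q(e)\rangle.
\end{align*}
We conclude using $\|q\|\leqslant b$ and mass transport.
\end{proof}

\subsection{Conducting edges}\label{ssC}

Let $\PP$ be branching. By the boundary theory of Herglotz functions and Fubini's theorem, almost every $\lambda$ has the following two properties. First, $\E\rho_{\lambda+\ii\eta}(o)$ is bounded as $\eta\to0$. Second, almost surely, all the $G(x,y)$ and $g_e$ have finite limits at $\lambda+\ii0$, and those of $G(x,x)$ and $g_e$ are nonzero. Fix such a $\lambda$. Call $e$ \emph{live} if $\beta_e(\lambda+\ii0)>0$, and let $\ell(x)$ be the number of live edges leaving $x$.

\begin{lemma}\label{llive}
One of the following holds almost surely, and the alternative is deterministic.
\begin{enumerate}
\item $\rho_{\lambda+\ii0}(x)=0$ for all $x$.
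\item $\rho_{\lambda+\ii0}(x)>0$ for all $x$, and some vertex $y_0$ has $\ell(y_0)\geqslant3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{g3}, an edge $e$ is live if and only if some $e'$ with $e\to e'$ is live. Also, $\rho_{\lambda+\ii0}(x)>0$ if and only if $\ell(x)\geqslant1$. By ergodicity, either almost surely no edge is live, which is case (1), or almost surely some edge is live.

A live edge starts an infinite ray of live edges, and every geodesic ray that merges with this one is live. Thus $\ell\geqslant1$ everywhere. The number of live edges entering $x$ is $\deg x$ if $\ell(x)\geqslant2$, and $\deg x-1$ if $\ell(x)=1$. Mass transport gives $\E\ell(o)=\E\deg o-\PP(\ell(o)=1)$, that is,
\[
\E\max(\ell(o),2)=\E\deg o>2.
\]
So $\PP(\ell(o)\geqslant3)>0$, and ergodicity gives (2).
\end{proof}

Let $\mathscr G_z(R,\delta)$ be the set of $(\T,o)$ for which there are an integer $r\in[k+1,R]$ and an oriented edge $e_0$ in $B(o,R+1)$ with the following properties.
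\begin{itemize}
\item[(a)] We have $|G(x,y)|<R$ for $x,y\in B(o,r+k)$, and $\rho>1/R$ on $B(o,1)$.
\item[(b)] Each edge $e$ leaving $B(o,r)$ has $\beta_e<R$. Moreover, either $\beta_e<\delta$, or $e$ is joined to $e_0$ by a chain of oriented edges in $B(o,R+1)$, in which consecutive edges are related by $\to$, in either order, with conductance greater than $1/R$.
\end{itemize}
This set is open in $\mathscr T$.

\begin{lemma}\label{lgood}
In case (2) of Lemma \ref{llive},
\[
\lim_{R\to\infty}\inf_{\delta>0}\liminf_{\eta\to0}\PP\big(\mathscr G_{\lambda+\ii\eta}(R,\delta)\big)=1.
\]
\end{lemma}

\begin{proof}
Choose $r\geqslant k+1$ with $y_0\in B(o,r)$, and let $e_0$ be a live edge leaving $y_0$. Let $e$ be a live edge leaving $B(o,r)$, and let $e_1\to\dots\to e_l=e$ be the geodesic starting at $y_0$. Each $e_j$ is live, since it leads to $e$. Each $\bar e_j$ is live, since it leads to another live edge leaving $y_0$. So the conductances along this geodesic are positive at $\lambda+\ii0$. If $e_1\neq e_0$, take a third live edge $f$ leaving $y_0$. Then $c(\bar f,e_1)$ and $c(\bar f,e_0)$ are positive at $\lambda+\ii0$.

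For the edges that are not live, $\beta_e\to0$. Hence there is almost surely an $R$ such that, for every $\delta>0$, we have $(\T,o)\in\mathscr G_{\lambda+\ii\eta}(R,\delta)$ for all small $\eta$. Fatou's lemma completes the proof.
\end{proof}

\begin{lemma}\label{llocal}
If $(\T_m,o)\in\mathscr G_z(R,\delta)$, then
\begin{multline*}
\sum_{y\sim o}\|U(o)-U(y)\|+\sum_{y\in B(o,k)}\|\W(o,y)-U(o)\Im G(o,y)\|\\
\leqslant C_R\bigg(\eta+\delta+\Big(\sum_{v\in B(o,R+1)}\mathcal D(v)\Big)^{1/2}\bigg).
\end{multline*}
\end{lemma}

\begin{proof}
Denote the large parenthesis by $\epsilon$, and let $x,y\in B(o,k+1)$. Split the sum defining $\W(x,y)$ according to the branches $\T_e$, with $e$ leaving $B(o,r)$. The pairs that are not in a common branch lie in $B(o,r+k)$. By \eqref{branch} and (a),
\[
\W(x,y)=\sum_eG(x,e^-)\overline{G(y,e^-)}\beta_eq(e)+O_R(\eta).
\]
Subtract $q(e_0)$ times the same formula for the kernel $\mathbf 1$. By (b), we have $\beta_e\|q(e)-q(e_0)\|\leqslant C_R\epsilon$ for every $e$ in the sum. Thus
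\[
\|\W(x,y)-q(e_0)\Im G(x,y)\|\leqslant C_R\epsilon.
\]
Taking $x=y\in B(o,1)$ gives $\|U(x)-q(e_0)\|\leqslant C_R\epsilon$, and the claim follows.
\end{proof}

\subsection{The main estimate}\label{ssM}

With $\bar U=\av_x\int_NU(x)$, put
\[
\mathcal E_z(\Q)=\av_x\sum_{y\in B(x,k)}\|\W(x,y)-\bar U\Im G(x,y)\|.
\]

\begin{prop}\label{pmain}
Assume \textbf{[ERG]}, and assume that $\PP_m$ converges to a branching law $\PP$. For every nonnegative $\chi\in C_c(\R)$,
\[
\limsup_{\eta\to0}\limsup_{m\to\infty}\sup_{\Q\in\mathscr O_{m,k}}\int\chi(\lambda)\mathcal E_{\lambda+\ii\eta}(\Q)\,d\lambda\leqslant C\int\chi\,d\sigma.
\]
\end{prop}

\begin{proof}
Let $\mathcal E^\wedge_z(\Q)$ be defined like $\mathcal E_z(\Q)$, with each norm $t$ replaced by $t\wedge1=\min(t,1)$. Say that a quantity is \emph{negligible} if it vanishes under $\lim_{\eta\to0}\limsup_{m\to\infty}\sup_\Q$. We first show that $\mathcal E^\wedge_{\lambda+\ii\eta}$ is negligible for every $\lambda$ as in \S\,\ref{ssC}.

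By \eqref{bounds},
\begin{equation}\label{triv}
\|\W(x,y)-\bar U\Im G(x,y)\|\leqslant b\big(\rho(x)+\rho(y)\big).
\end{equation}
In case (1) of Lemma \ref{llive}, the claim follows because $\E[1\wedge\rho(o)]\to0$.

In case (2), consider
\[
\Theta=\av_x\Big[\sum_{y\sim x}\|U(x)-U(y)\|^2+\sum_{y\in B(x,k)}1\wedge\|\W(x,y)-U(x)\Im G(x,y)\|\Big].
\]
The bracket is at most $C$. Since $\mathscr G_z(R,\delta)$ is open, Lemma \ref{llocal} and Proposition \ref{penergy} give
\[
\limsup_{m\to\infty}\sup_\Q\Theta\leqslant C\big(1-\PP(\mathscr G_z(R,\delta))\big)+C_R\Big(\eta+\delta+\sqrt{\eta\,\E\rho_z(o)}\Big).
\]
Let $\eta\to0$, then $\delta\to0$, then $R\to\infty$. By Lemma \ref{lgood}, $\Theta$ is negligible. Applying \textbf{[ERG]} to $U/b$, we find that $\av_x\|U(x)-\bar U\|$ is negligible. Using $1\wedge t\leqslant\sqrt t$ and Cauchy-Schwarz, we get
\[
\mathcal E^\wedge_z\leqslant\Theta+b\big(\av_x\rho(x)\big)^{1/2}\big(\av_x\|U(x)-\bar U\|\big)^{1/2}.
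\]
This proves the claim, because $\av_x\rho(x)\to\E\rho_z(o)$, which is bounded as $\eta\to0$.

For $M\geqslant1$, inequality \eqref{triv} implies
\[
\mathcal E_z\leqslant2bM\,\mathcal E^\wedge_z+2b^2\av_x(\rho_z(x)-M)_+.
\]
The function $\sup_\Q\mathcal E_z^\wedge$ is lower semicontinuous and at most $b$. By dominated convergence, its integral against $\chi$ vanishes in the limit. For the second term, let $\mu_o'$ be the density of the absolutely continuous part of $\mu_o$. Since $(\rho-M)_+=\rho-\rho\wedge M$,
\[
\lim_{\eta\to0}\int\chi\,\E(\rho_{\lambda+\ii\eta}(o)-M)_+\,d\lambda=\pi\int\chi\,d\nu-\E\int\chi\cdot(\pi\mu_o'\wedge M)\,d\lambda.
\]
As $M\to\infty$, the right side tends to $\pi\int\chi\,d\sigma$.
\end{proof}

\section{Quantum Ergodicity}\label{sQE}

In \S\,\ref{ssV}, we bound the variance by a trace of resolvents. In \S\S\,\ref{ssS}, \ref{ssP}, and \ref{ssU}, we prove the three parts of Theorem \ref{t1}.

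\subsection{Quantum variance}\label{ssV}

Write $n=\dim F_{m,p}$, $A=T_{\Q,p}$, $A_{ij}=\langle Au_i,u_j\rangle$, and $\omega_\eta(t)=\eta/(t^2+\eta^2)$. Put
\[
\hat c(\lambda)=\frac{\sum_i\omega_\eta(\lambda_i-\lambda)A_{ii}}{\sum_i\omega_\eta(\lambda_i-\lambda)}.
\]
Let $\widehat{\Var}{}^I_\eta$ be the sum \eqref{var} with $\hat c(\lambda_i)$ in place of $\langle\Q\rangle_{\lambda_i+\ii\eta}$. Let $\mathrm{Off}^I_\eta$ be the contribution of the terms $i\neq j$.

Fix $\eta$. By Proposition \ref{ptrace} and Lemma \ref{lT}, we have $\hat c(\lambda)-\langle\Q\rangle_{\lambda+\ii\eta}\to0$ uniformly on $I$, in either limit. Hence
\begin{equation}\label{hat}
\Var^I_\eta\leqslant2\widehat{\Var}{}^I_\eta+o(1).
\end{equation}

\begin{lemma}\label{lvar}
Let $I_\eta=I+[-\eta,\eta]$. For any bounded measurable function $c(\lambda)$,
\begin{equation}\label{v1}
\widehat{\Var}{}^I_\eta\leqslant\mathrm{Off}^I_\eta+\frac{16}n\int_{I_\eta}\sum_i\omega_\eta(\lambda_i-\lambda)|A_{ii}-c(\lambda)|^2\,d\lambda.
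\end{equation}
Moreover, let $\chi$ be a compactly supported Lipschitz function with $1_{I_\eta}\leqslant\chi\leqslant1$, and put
\[
K(\lambda)=\frac\eta n\Tr\big[(A-c(\lambda))^*(H_{m,p}-z)^{-1}(A-c(\lambda))(H_{m,p}-\bar z)^{-1}\big].
\]
Then
\begin{equation}\label{v2}
\widehat{\Var}{}^I_\eta\leqslant16\Re\int\chi K\,d\lambda+C_\chi\sqrt\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $S(\lambda)=\sum_i\omega_\eta(\lambda_i-\lambda)|A_{ii}-\hat c(\lambda)|^2$. This is the minimum of the integrand of \eqref{v1} over all values of $c(\lambda)$. Cover $I$ by disjoint intervals $J\subset I_\eta$ of length $\eta$, and let $n_J$ count the eigenvalues in $J$.

For $\lambda,\lambda_i\in J$, we have $\omega_\eta(\lambda_i-\lambda)\geqslant1/(2\eta)$ and $\omega_\eta(\cdot-\lambda_i)\leqslant3\omega_\eta(\cdot-\lambda)$. The first bound gives $\sum_{\lambda_i\in J}|A_{ii}-\hat c(\lambda)|^2\leqslant2\eta S(\lambda)$. Both bounds, with Jensen's inequality, give $|\hat c(\lambda_i)-\hat c(\lambda)|^2\leqslant6\eta S(\lambda)/n_J$. So
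\[
\sum_{\lambda_i\in J}|A_{ii}-\hat c(\lambda_i)|^2\leqslant16\eta S(\lambda).
\]
Averaging over $\lambda\in J$ and summing over $J$ proves \eqref{v1}.

Next,
\[
nK(\lambda)=\sum_i\omega_\eta(\lambda_i-\lambda)|A_{ii}-c(\lambda)|^2+\sum_{i\neq j}\frac{\eta|A_{ij}|^2}{(\lambda_j-z)(\lambda_i-\bar z)}.
\]
The second sum does not involve $c$. By residues,
\[
\Re\int\frac{\eta\,d\lambda}{(\lambda_j-z)(\lambda_i-\bar z)}=\frac{4\pi\eta^2}{4\eta^2+(\lambda_i-\lambda_j)^2}.
\]
This is positive, and at least $4\pi/5$ when $|\lambda_i-\lambda_j|\leqslant\eta$. By Cauchy-Schwarz, inserting the factor $\chi(\lambda)$ in the integral instead of $\chi(\lambda_i)$ costs at most
\[
\Big(\pi\int|\chi(\lambda)-\chi(\lambda_i)|^2\omega_\eta(\lambda_i-\lambda)\,d\lambda\Big)^{1/2}\leqslant C_\chi\sqrt\eta.
\]
Since $\sum_{i,j}|A_{ij}|^2\leqslant b^2n$, inequality \eqref{v2} follows from \eqref{v1}.
\end{proof}

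\begin{prop}\label{pred}
For fixed $\eta$ and $\chi$ as in Lemma \ref{lvar}, in either limit,
\[
\Var^I_\eta(\Q,p)\leqslant C\int\chi(\lambda)\mathcal E_{\lambda+\ii\eta}(\Q)\,d\lambda+C_\chi\sqrt\eta+o(1).
\]
\end{prop}

\begin{proof}
Take $c=c(\lambda)=\langle\Q\rangle_z$, so that $|c|\leqslant b$ by \eqref{bounds}. Apply Proposition \ref{ptrace} to the four terms of $K$ that come from $\Q$ and $\mathbf 1$. Uniformly on the support of $\chi$,
\[
K(\lambda)=(\Q-c\mathbf 1,\W-c\Im G)_p+o(1).
\]
By \eqref{mean} and the identity $\tr_pT_{f,p}=\int_Nf$, we have $(\Q-c\mathbf 1,\Im G)_p=0$. So we may replace $\W-c\Im G$ by $\W-\bar U\Im G$. Lemma \ref{lT} then gives
\[
|K(\lambda)|\leqslant(1+b)\mathcal E_z(\Q)+o(1).
\]
Now use \eqref{hat} and \eqref{v2}.
\end{proof}

\subsection{Uniform large scale QE}\label{ssS}

\begin{proof}[Proof of Theorem \ref{t1}(1)]
By Lemma \ref{lbr}, $\PP$ is branching. Let $\chi$ be as above and equal to one near $I$. By Propositions \ref{pmain} and \ref{pred}, the limit in the theorem is at most $C\int\chi\,d\sigma$. Let $\chi$ decrease to $1_I$.
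\end{proof}

\subsection{Large spin QE}\label{ssP}

\begin{proof}[Proof of Theorem \ref{t1}(2)]
Replace $\B$ by the closed absolutely convex hull of $1$ and of the $\mathsf G$-orbits of the values of $\Q$. There are finitely many such orbits. They are relatively compact in $L^2(N)$, because $\mathsf G$ acts on $N$ by isometries. So the new set $\B$ is compact. By Lemma \ref{lbr}(2), Proposition \ref{pmain} applies to the constant series $X_m$, whose limit is $\PP_m$. We conclude with Proposition \ref{pred}, as before.
\end{proof}

\subsection{Strong uniform QE}\label{ssU}

We need to make the limit $\eta\to0$ in part (2) uniform in $m$.

\begin{lemma}\label{lscale}
Let $I'$ be a compact interval containing $I$ in its interior, and let $\eta_0>0$. For all $m$, $p$, $\Q$, and all $\eta\leqslant\min(\eta_0,\frac12\dist(I,\partial I'))$,
\[
\widehat{\Var}{}^I_\eta\leqslant C\Var^{I'}_{\eta_0}+C_{I,I',\eta_0}\,\eta.
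\]
\end{lemma}

\begin{proof}
Clearly $\mathrm{Off}^I_\eta\leqslant\mathrm{Off}^{I'}_{\eta_0}$. Use \eqref{v1} with $c(\lambda)=\langle\Q\rangle_{\lambda+\ii\eta_0}$. By \eqref{mean},
\[
c=\frac{\omega_{\eta_0}*\nu_\Q}{\omega_{\eta_0}*\nu_m}
\]
for a complex measure $\nu_\Q$ with $|\nu_\Q|\leqslant b\nu_m$. Since $|\omega_{\eta_0}'|\leqslant\omega_{\eta_0}/\eta_0$, we have $|c|\leqslant b$ and $|c'|\leqslant2b/\eta_0$. Thus an index with $\lambda_i\in I'$ contributes at most $2\pi|A_{ii}-c(\lambda_i)|^2+C\eta/\eta_0$ to the integral in \eqref{v1}. Any other index contributes at most $C_{I,I'}\eta(|A_{ii}|^2+1)$. Finally, $\sum_i|A_{ii}|^2\leqslant b^2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(3)]
For any double series, as observed in \cite[\S\,4.3]{Ma},
\[
\limsup_{\max(m,p)\to\infty}a_{m,p}=\max\Big(\limsup_{m\to\infty}\sup_pa_{m,p},\ \sup_m\limsup_{p\to\infty}a_{m,p}\Big).
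\]
Part (1) controls the first term. For the second, fix $\varepsilon>0$, and choose $I'$ as in Lemma \ref{lscale} with $\sigma(I')\leqslant\sigma(I)+\varepsilon$. By part (1), there are $\eta_0$ and $m_0$ such that $\Var^{I'}_{\eta_0}(\Q_m,p)\leqslant C(\sigma(I)+2\varepsilon)$ for all $m\geqslant m_0$ and all $p$. By \eqref{hat} and Lemma \ref{lscale}, for small $\eta$,
\[
\sup_{m\geqslant m_0}\limsup_{p\to\infty}\Var^I_\eta(\Q_m,p)\leqslant C(\sigma(I)+2\varepsilon)+C_{I,I',\eta_0}\,\eta.
\]
Part (2) handles the finitely many $m<m_0$. Let $\eta\to0$, and then $\varepsilon\to0$.
\end{proof}

\section{Necessity of the Assumptions}\label{sconv}

In \S\,\ref{ssMS}, we prove a result on the singular spectrum of branching trees. In \S\,\ref{ssD}, we deduce Theorem \ref{t2}. In \S\,\ref{ssCh}, we prove Theorem \ref{t3}.

We use Poltoratski's theorem \cite{Po,JL} in the following form. Let $\varsigma$ be a finite positive singular measure on $\R$, and let $\mu=f\varsigma+\mu^\perp$ be a finite complex measure, with $\mu^\perp\perp\varsigma$. Write $s_\mu(z)=\int(t-z)^{-1}d\mu(t)$. Then, for $\varsigma$-almost every $\lambda$, as $\eta\to0$,
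\begin{equation}\label{polt}
|s_\varsigma(\lambda+\ii\eta)|\to\infty,\qquad\frac{s_\mu(\lambda+\ii\eta)}{s_\varsigma(\lambda+\ii\eta)}\to f(\lambda).
\end{equation}
This is the usual statement, applied with the reference measure $\varsigma+|\mu^\perp|$.

\subsection{Mutual singularity}\label{ssMS}

\begin{theo}\label{tms}
Let $\PP$ be branching, and let $\varsigma$ be a fixed finite singular continuous measure. Then $\mu_o\perp\varsigma$ almost surely.
\end{theo}

\begin{proof}
By \eqref{polt} and Fubini's theorem, for $\varsigma$-almost every $\lambda$, the limits
\[
\Psi(x,y)=\lim_{\eta\to0}\frac{G_{\lambda+\ii\eta}(x,y)}{s_\varsigma(\lambda+\ii\eta)}
\]
exist almost surely. They are the densities of the spectral measures with respect to $\varsigma$, so they form a real positive semidefinite kernel. Since $\varsigma$ has no atoms, we may also assume that, almost surely, $\lambda$ is not an eigenvalue of the restriction of $H_\T$ to any finite set. Fix such a $\lambda$, and put
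\[
S=\{x:\Psi(x,x)>0\}.
\]
It suffices to show that $S$ is almost surely empty. Suppose that $\PP(o\in S)>0$.

Dividing $(H_\T-z)G=\mathrm{Id}$ by $s_\varsigma$ gives $(H_\T-\lambda)\Psi(\cdot,x)=0$ pointwise. The function $\Psi(\cdot,x)$ vanishes outside $S$. This has two consequences. First, every component of $S$ is infinite, by our choice of $\lambda$. Writing $\deg_S$ for the degree in $S$, we get from \cite[Theorem 6.1]{AL}
\begin{equation}\label{low}
\E[1_{o\in S}\deg_So]\geqslant2\PP(o\in S).
\end{equation}
Second, let $\partial S$ be the set of vertices outside $S$ with a neighbor in $S$. By the eigenvalue equation at $y\in\partial S$, there are distinct neighbors $x,v\in S$ of $y$ with $\Psi(x,v)\neq0$.

Define
\[
\kappa_\eta(x,v)=\frac{|G(x,v)|^2}{|G(x,x)G(v,v)|}.
\]
By \eqref{g1}, $\kappa_\eta$ is multiplicative along geodesics. For $x,v\in S$, it converges to $\Psi(x,v)^2/(\Psi(x,x)\Psi(v,v))$. If $x\sim v$, the Schur complement formula gives
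\[
G(x,x)G(v,v)-G(x,v)^2=-G(x,v)/w_{xv}.
\]
Dividing by $s_\varsigma^2$ shows that $\kappa_\eta\to1$ on the edges of $S$.

We now build a random forest on $S$. Its links are the edges of $S$, and one further link for each $y\in\partial S$. That link joins a pair of distinct neighbors of $y$ in $S$, chosen uniformly and independently. A simple path of links follows a geodesic of $\T$.

Put $S_\eta=\{x\in S:|G(x,x)|\geqslant1\}$. Retain each link with both ends in $S_\eta$ independently with probability $1\wedge\kappa_\eta$, and delete all other links. Given $\T$, the expected size of the cluster of $x\in S_\eta$ is at most
\[
\sum_{v\in S_\eta}\kappa_\eta(x,v)\leqslant\sum_v|G(x,v)|^2<\infty.
\]
So all clusters are finite trees, and each has average degree less than two. By mass transport, the expected number of retained links at $o$ is at most $2\PP(o\in S)$.

As $\eta\to0$, every vertex of $S$ eventually lies in $S_\eta$. By dominated convergence,
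\[
\E[1_{o\in S}\deg_So]+\alpha\leqslant2\PP(o\in S),
\]
where $\alpha$ is the limiting contribution of the links across $\partial S$. By the second consequence above, $\alpha>0$ unless $\partial S$ is almost surely empty. So \eqref{low} forces $\partial S=\emptyset$, and $S=\T$ by ergodicity. Then $\E\deg o\leqslant2$, a contradiction.
\end{proof}

\subsection{Delocalization and absolute continuity}\label{ssD}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $I^\circ$ be the interior of $I$, and consider the measure $\mathsf M=d\PP\,d\mu_o(\lambda)$ on $\mathscr T\times I^\circ$. We claim that $\mathsf M\ll\PP\otimes\nu$.

Let $\Phi$ be a finite sum of products $F(\T,o)\varphi(\lambda)$, with $F$ bounded continuous and $\varphi\in C_c(I^\circ)$. Suppose that $0\leqslant\Phi\leqslant1$. Apply Proposition \ref{ptrace} with $p=0$, and then \eqref{del1}, to each product. This gives
\begin{align*}
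\int\Phi\,d\mathsf M&=\lim_{m\to\infty}\frac1{|X_m|}\sum_{\lambda_i\in I}\av_x\Phi\big((\T_m,x),\lambda_i\big)\theta_{m,i}(x)\\
&\leqslant M\int\Phi\,d(\PP\otimes\nu)+\varepsilon(M).
\end{align*}
By \eqref{del2}, $\varepsilon(M)$ is independent of $\Phi$ and tends to zero as $M\to\infty$.

Given a compact set $Z$ inside an open set $O$, there is such a function with $1_Z\leqslant\Phi\leqslant1_O$, of the form $1-\prod_l(1-F_l\varphi_l)$. So every compact $\PP\otimes\nu$-null set is $\mathsf M$-null, and the claim follows by regularity.

Consequently, $\mu_o\ll\nu$ on $I^\circ$ almost surely. By Theorem \ref{tms}, $\mu_o$ is also singular to the singular continuous part of $\nu$. Hence, on $I^\circ$, it is absolutely continuous with respect to the sum of the other two parts of $\nu$.
\end{proof}

\subsection{The characterization}\label{ssCh}

\begin{lemma}\label{lind}
Assume that $\PP_m$ converges to an ergodic law $\PP$. Let $h_m\colon X_m\to\mathbb C$ be uniformly bounded, with energy tending to zero. For every bounded continuous $F$ on $\mathscr T$,
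\[
\av_xh_m(x)F(\T_m,x)-\E F\cdot\av_xh_m(x)\to0.
\]
\end{lemma}

\begin{proof}
The operator $\Pi f(x)=f(x)+\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$ is a nonnegative selfadjoint contraction on each $L^2(X_m)$ and on $L^2(\PP)$. For fixed $t$, we have $\Pi^th_m-h_m\to0$ in $L^2$. So we may replace $F$ by $\Pi^tF$, which is again continuous. By ergodicity, $\Pi^tF\to\E F$ in $L^2(\PP)$ as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
\emph{(1) implies (2).} Equation \eqref{qe} follows from Theorem \ref{t1}(1). Put $\theta_z(x)=\rho_z(x)/\av_y\rho_z(y)$ on $X_m$. For fixed $\eta$, local convergence and equicontinuity in $\lambda$ give
\[
\lim_{m\to\infty}\frac1{|X_m|}\sum_{\lambda_i\in I}\av_x(\theta_{\lambda_i+\ii\eta}(x)-M)_+=\int_I\E\Big(\frac{\rho_{\lambda+\ii\eta}(o)}{\E\rho_{\lambda+\ii\eta}(o)}-M\Big)_+d\nu(\lambda).
\]
Since $\sigma(I)=0$, the measure $\nu$ has density $\E\mu_o'$ on $I$. For $\nu$-almost every $\lambda\in I$, the ratio on the right therefore converges almost surely to $\mu_o'(\lambda)/\E\mu_o'(\lambda)$ as $\eta\to0$. By Scheff\'e's lemma, it converges in $L^1(\PP)$. So the right side vanishes as $\eta\to0$ and then $M\to\infty$. Taking $\theta_{m,i}=\theta_{\lambda_i+\ii\eta_m}$, with $\eta_m\to0$ slowly enough, gives \eqref{del1} and \eqref{del2}.

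\emph{(2) implies $\sigma(I)=0$.} By Theorem \ref{t2}, it suffices to exclude an atom $\lambda_0\in I^\circ$ of $\nu$. Take $p=0$, $n=|X_m|$, and independent random signs $a(x)$. Let $\mathsf P$ be the spectral projection on $J=[\lambda_0-\eta/2,\lambda_0+\eta/2]$, where $\eta$ is small enough that $J\subset I$. Then
\[
\Var^I_\eta(a,0)\geqslant\frac1{2n}\|\mathsf Pa\mathsf P\|_{\mathrm{HS}}^2-\frac1n\sum_{\lambda_i\in J}|\langle a\rangle_{\lambda_i+\ii\eta}|^2.
\]
Average over the signs. For fixed $\eta$, the last term becomes $O(1/n)$. The first becomes $\frac1{2n}\sum_x\mathsf P(x,x)^2\geqslant\frac12(\Tr\mathsf P/n)^2$, whose lower limit is at least $\frac12\nu(\{\lambda_0\})^2$. This contradicts \eqref{qe}.

\emph{(2) implies \textbf{[ERG]}.} Suppose that \textbf{[ERG]} fails. Along a subsequence, there are equivariant maps $f_m\colon\T_m\to\B$ with energy tending to zero and variance at least some $\varepsilon>0$. View $f_m$ as an element of $\mathscr O_{m,0}$. By Lemma \ref{lT}, we can choose $p=p_m$ so that
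\[
h_m(x)=\tr_p\big[T_{f_m(x)-\bar f_m,p}^*T_{f_m(x)-\bar f_m,p}\big]
\]
has average at least $\varepsilon/2$. By the same lemma, $h_m$ is bounded and its energy tends to zero.

Put $A=T_{f_m,p}-\bar f_m$ and $n=\dim F_{m,p}$, and fix $\eta$. The commutator $[H_{m,p},A]$ has kernel $w_{xy}T_{f_m(y)-f_m(x),p}$ on the edges, so $\|[H_{m,p},A]\|_{\mathrm{HS}}^2=o(n)$. Hence
\[
\sum_{|\lambda_i-\lambda_j|>\eta}|\langle Au_i,u_j\rangle|^2=o(n).
\]
Lemma \ref{lind}, applied to $x\mapsto\int_Nf_m(x)$, shows that $\langle f_m\rangle_{\lambda+\ii\eta}-\bar f_m\to0$. By equicontinuity, this is uniform on $I$. Choose a continuous $\varphi$ with $0\leqslant\varphi\leqslant1_I$ and $\int\varphi\,d\nu>0$. By Proposition \ref{ptrace} and Lemma \ref{lind},
\begin{align*}
\Var^I_\eta(f_m,p_m)&\geqslant\frac1n\Tr[A^*A\varphi(H_{m,p})]-o(1)\\
&=\av_xh_m(x)\varphi(H_{\T_m})(x,x)-o(1)\geqslant\frac\varepsilon2\int\varphi\,d\nu-o(1).
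\end{align*}
The lower bound does not depend on $\eta$, which contradicts \eqref{qe}.
\end{proof}

\section{Questions}\label{sq}

The proof of Theorem \ref{t3} uses \textbf{[DEL]} only through Theorem \ref{t2}. We do not know whether \eqref{qe} alone can hold in the presence of singular spectrum, necessarily with densities that are not uniformly integrable.

Our arguments give no rate of convergence, and they use the bound on the degrees. It would be natural to extend Theorem \ref{t1} to the giant component of a sparse Erd\H{o}s-R\'enyi graph.

\end{document}
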